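# The generic rate of approximation by linear lattice orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generic Diophantine exponent of $\mathrm{SL}_n(\mathbb Z)$ acting on $k$-frames in $\mathbb R^n$ is $(n-1)(n-k)/nk$, for all $1\le k<n$. This solves a problem of Laurent. For every lattice in $\mathrm{SL}_2(\mathbb R)$ we prove the conjecture of Laurent and Nogueira that each dense orbit in the plane has generic exponent $1/2$. We also compute the uniform exponent of each such orbit, and prove a Khintchine theorem for every nonzero target.

## 1. Introduction

Let $\Gamma$ be a lattice in $G=\mathrm{SL}_n(\mathbb R)$ and let $1\le k<n$. A *frame* is a real $n\times k$ matrix of rank $k$. For frames $x,y$, define two exponents:

- $\mu(x,y)$ is the supremum of those $\nu$ for which $\|\gamma x-y\|\le\|\gamma\|^{-\nu}$ has infinitely many solutions $\gamma\in\Gamma$.
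- $\hat\mu(x,y)$ is the supremum of those $\nu$ for which the system $\|\gamma\|\le T$, $\|\gamma x-y\|\le T^{-\nu}$ is solvable for all large $T$.

We have $\hat\mu\le\mu$ unless $y\in\Gamma x$. A volume count predicts that both exponents generically equal
$$\mu^*=\frac{(n-1)(n-k)}{nk}.$$

### Previous results

For $\mathrm{SL}_2(\mathbb Z)$, Laurent and Nogueira [LN1] proved $1/3\le\hat\mu\le\mu\le1/2$ almost everywhere. In [LN2] they conjectured that, for every lattice in $\mathrm{SL}_2(\mathbb R)$ and every dense orbit $\Gamma x$, one has $\mu(x,y)=1/2$ for almost every $y$.

For general lattices in $\mathrm{SL}_2(\mathbb R)$, Maucourant and Weiss [MW] obtained the lower bound $(1-2\tau)/144$, where $\tau\in[0,1/2)$ measures the spectral gap. Kelmer [K] proved $\hat\mu\ge(1-2\tau)/3$ for every $y$ and almost every $x$.

For $\mathrm{SL}_n(\mathbb Z)$, Laurent [La] proved $\mu\le\mu^*$ almost everywhere. For $k=1$ and $n\ge3$ he recorded the lower bound $(n-1)/n$, which comes from work of Ghosh, Gorodnik and Nevo [GGN1]. His Problem 3 asks for a proof of equality for every pair $(n,k)$, or at least for one pair. In [GGN2, §1.1] the exact generic exponent of the linear action is listed as open for every lattice and every dimension. I know of no case settled since.

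### New results

**Theorem 1.** Let $\Gamma$ have finite index in $\mathrm{SL}_n(\mathbb Z)$ and let $1\le k<n$. Then $\mu(x,y)=\hat\mu(x,y)=\mu^*$ for almost every pair $(x,y)$.

**Theorem 2.** Let $\Gamma$ be any lattice in $\mathrm{SL}_2(\mathbb R)$ and let $y\in\mathbb R^2\setminus\{0\}$.

(a) Let $\psi>0$ be non-increasing. The set of $x$ for which $|\gamma x-y|\le\psi(\|\gamma\|)$ has infinitely many solutions is null if $\sum_{q\ge1}\psi(q)^2<\infty$, and conull otherwise.

(b) For almost every $x$, we have $\mu(x,y)=\hat\mu(x,y)=1/2$.

Let $\Lambda\subset\mathbb R^2$ be the discrete set of cusp vectors of $\Gamma$, defined in §3. It is empty if $\Gamma$ is cocompact, and it is the set of primitive vectors if $\Gamma=\mathrm{SL}_2(\mathbb Z)$. Put
$$\omega(x)=\inf\{\omega\ge1:\ |x\wedge w|\gg|w|^{-\omega}\text{ for all }w\in\Lambda\}\in[1,\infty].$$

**Theorem 3.** Let $\Gamma$ be any lattice in $\mathrm{SL}_2(\mathbb R)$ and let $\Gamma x$ be dense in $\mathbb R^2$. Then for almost every $y$,
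$$\mu(x,y)=\tfrac12,\qquad \hat\mu(x,y)=\min\{\tfrac12,\ 1/\omega(x)\}.$$

For $n\ge3$ we do not treat other lattices, nor the variant in [GGN1] that bounds $\|\gamma^{-1}\|$ instead of $\|\gamma\|$.

### Method

Athreya [A] attaches a discrete set of vectors equivariantly to each point of a parameter space. Cusp excursions of unipotent orbits are then read off from Diophantine properties of that set by linear algebra.

We apply this idea to the *close returns* of an orbit. To $\Gamma g$ we attach the discrete set of matrices $g^{-1}\Gamma g$, and a close return is a point of this set in a thin region. If there are few such points, a second moment argument shows that the orbit spreads at the optimal rate. Spectral gaps are then needed only to gain some positive power, so their size is irrelevant.

In the plane we count close returns using Athreya's sets of cusp vectors and their Minkowski property. The number $1+\omega(x)$ is his Diophantine exponent of such a set. The overlap estimate resembles Córdoba's $L^2$ argument for Kakeya sets.

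In higher dimension we sort close returns by characteristic polynomial. We count them through the Latimer–MacDuffee correspondence and zeta functions of orders, in the spirit of Yun [Y]. Related counts of matrices in cubes appear in [BGS, Ha], but are not used here.

Throughout, $\|\cdot\|$ is the operator norm, and $|\cdot|$ denotes Euclidean length or Lebesgue measure. Implied constants may depend on $\Gamma$, $n$ and $\varepsilon$.

## 2. Duality and the upper bound

Let $X=\Gamma\backslash G$, with Haar measure $m$ normalized by $m(X)=1$. Let $E=(e_1|\cdots|e_k)$. As in [GGN2], write $x=gE$, $y=g'E$ and $h=g'^{-1}\gamma g$. Then
$$\|\gamma x-y\|\asymp\|hE-E\|,\qquad\|\gamma\|\asymp\|h\|,\tag{2.1}$$
uniformly for $g,g'$ in compact sets. A set of frames is null exactly when its preimage in $G$ is null.

Put $F(\delta,T)=\{h\in G:\|hE-E\|\le\delta,\ \|h\|\le T\}$. For $\delta\le1/2$ and $T\ge1$,
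$$m(F(\delta,T))\ll\delta^{nk}\,T^{(n-1)(n-k)}.$$
Indeed, $h$ is a bounded matrix determined by $hE$, times an element of norm $O(T)$ in the stabilizer $\mathrm{SL}_{n-k}(\mathbb R)\ltimes\mathbb R^{k(n-k)}$. The norm ball of radius $T$ in $\mathrm{SL}_j(\mathbb R)$ has volume $O(T^{j(j-1)})$.

Fix one of $g,g'$ and let the other range over a compact set. A solution of $\|\gamma x-y\|\le\psi(\|\gamma\|)$ with $2^j\le\|\gamma\|<2^{j+1}$ gives $h\in F(C\psi(2^j),C2^j)$. By Borel–Cantelli, there are almost surely only finitely many solutions if
$$\sum_j\psi(2^j)^{nk}\,2^{j(n-1)(n-k)}<\infty.$$
This proves the convergence half of Theorem 2(a). It also proves $\hat\mu\le\mu\le\mu^*$ almost everywhere, with either $x$ or $y$ fixed.

To prove lower bounds for $\hat\mu$, it suffices to consider $T=2^j$.

## 3. Cusp vectors

In §§3–5 we take $n=2$. For $v\ne0$ let $p_v(z)=z+(v\wedge z)v$, and let $P_v$ be the cyclic group generated by $p_v$.

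Let $\Lambda$ be the set of $v$ whose stabilizer in $\Gamma$ is exactly $P_v$. It is $\Gamma$-invariant, and it contains one pair $\pm v$ on each line fixed by a parabolic element of $\Gamma$. The corresponding set for $g^{-1}\Gamma g$ is $\Lambda_g=g^{-1}\Lambda$.

Shimizu's lemma [Sh] says that in a discrete group containing $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, every nonzero lower left entry has absolute value at least $1$. Conjugating $v$ to $e_1$ and applying this to $p_w$ gives
$$|v\wedge w|\ge1\qquad(v,w\in\Lambda_g,\ w\ne\pm v).$$
Hence at most one pair $\pm v$ has length less than $1$. Also, distinct lines through vectors of length at most $R$ make angles at least $R^{-2}$. So if $v$ is a shortest vector of $\Lambda_g$, then
$$\#\{w\in\Lambda_g\setminus\{\pm v\}:|w|\le R\}\ll R^2\qquad(R>0).\tag{3.1}$$

Write $\lambda(g)=|v|$. The Minkowski property [A, §5] states that $\lambda(g)\ll1$. It holds because the complement of the cusp neighbourhoods in $X$ is compact.

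Given $g,g'$, choose shortest vectors $v\in\Lambda_g$ and $v'\in\Lambda_{g'}$. Call $\xi\in g'^{-1}\Gamma g$ *special* if $\xi v=\pm v'$. The special elements form at most two cosets $\xi_0P_v=P_{v'}\xi_0$. If $\Gamma$ is cocompact, no element is special and we put $\lambda=\infty$.

**Lemma 4.** For $R\ge1$, there are $O(R^2)$ non-special $\xi$ with $\|\xi\|\le R$, uniformly in $g,g'$. If $g=g'$, there are $O(1+R\lambda(g)^{-2})$ special ones.

*Proof.* In the cocompact case the injectivity radius is bounded below, and the norm ball has volume $O(R^2)$.

Otherwise, sort the elements by $w=\xi v\in\Lambda_{g'}$, which satisfies $|w|\le R|v|$. Those with a given $w$ have the form
$$\xi z=\xi_0z+l\,(v\wedge z)\,w,\qquad l\in\mathbb Z.\tag{3.2}$$
At most $1+2R/(|v||w|)$ of them have norm at most $R$. This proves the second claim. By (3.1), the sum of this bound over $w\ne\pm v'$ is $\ll R^2|v|^2+R^2\ll R^2$. ∎

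We use the coordinates
$$h(r,t,s)=\begin{pmatrix}1&0\\r&1\end{pmatrix}\begin{pmatrix}t&0\\0&1/t\end{pmatrix}\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad t>0.$$
The first column is $z=(t,tr)$, and $dm=\kappa t\,dr\,dt\,ds=\kappa\,dz\,ds$ for a constant $\kappa$. If $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)h(r,t,s)=h(r',t',s')$, then
$$a=\frac{t'}t-br,\qquad d=\frac t{t'}+br',\qquad c=\frac{t'r'}t-dr,\qquad b=tt'(s'-s).\tag{3.3}$$
With $A_R=\operatorname{diag}(R^{-1/2},R^{1/2})$ we also have
$$A_R\,h(r,t,s)\,A_R^{-1}=h(Rr,t,s/R).\tag{3.4}$$

## 4. Proof of Theorem 2(a)

Assume that the series diverges. Replacing $\psi(q)$ by $c\psi(Cq)$ preserves divergence, so after conjugating $\Gamma$ we may take $y=e_1$.

Choose a non-decreasing sequence $C_j\to\infty$ so slowly that
$$\delta_j=\tfrac14\min\{\psi(C_j2^j),2^{-j/2}\}$$
satisfies $\sum2^j\delta_j^2=\infty$. Put $g_j=A_{\delta_j}$, and choose $w_j\in\Lambda$ such that $g_j^{-1}w_j$ is shortest in $\Lambda_{g_j}$. Define
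$$S_j=\{(t,tr):|t-1|\le\delta_j,\ \delta_j/2\le\pm r\le\delta_j\}.$$

The sign is chosen so that the two terms of the determinant $w_j\wedge(t,tr)$ do not cancel. In the cocompact case either sign will do. Then $|w_j\wedge z|\gg\delta_j|w_j|$ on $S_j$. Since $|w_j|\gg1$ and $S_j$ has diameter $O(\delta_j)$,
$$\text{each }P_{w_j}\text{-orbit visits }S_j\text{ at most }O(1)\text{ times}.\tag{4.1}$$

Let $F_j=\{h(r,t,s):(t,tr)\in S_j,\ |s|\le2^j\}$ and $N_j(\Gamma g)=\sum_\gamma1_{F_j}(\gamma g)$. Then $m_j:=\int_XN_j\asymp2^j\delta_j^2$. For $i\le j$, unfolding and (3.3) give
$$\int_XN_iN_j=\sum_\gamma m(F_i\cap\gamma F_j)\ll2^i\sum_{\gamma:\ |b|\le2^{j+2}}|S_i\cap\gamma S_j|,$$
where $b$ is the upper right entry of $\gamma$.

Put $\xi=g_i^{-1}\gamma g_j$. By (4.1), the special $\xi$ contribute $O(|S_j|)=O(\delta_j^2)$ to the last sum.

For any nonzero term, (3.3) gives
$$|a|\ll1+|b|\delta_j,\qquad|d|\ll1+|b|\delta_i,\qquad|c|\ll\delta_i+|b|\delta_i\delta_j.$$
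Hence $\|\xi\|\ll\sqrt{\delta_i\delta_j}\,(|b|+1/\delta_j)$. By Lemma 4, for $B\ge1/\delta_j$ there are $O(\delta_i\delta_jB^2)$ non-special nonzero terms with $|b|\le B$.

The linear map $z\mapsto(z_1,(\gamma z)_1)$ has determinant $b$, so
$$|S_i\cap\gamma S_j|\ll\min\{\delta_j^2,\ \delta_i\delta_j/|b|\}.$$
Summing over $|b|\le1/\delta_j$, and then over dyadic ranges of $|b|$, we obtain
$$\int_XN_iN_j\ll2^i\big(\delta_i\delta_j+2^j\delta_i^2\delta_j^2\big)\ll2^{-(j-i)/2}\sqrt{m_im_j}+m_im_j.$$

It follows that $\int(\sum_{j\le J}N_j)^2\ll(\sum_{j\le J}m_j)^2$ for large $J$. By the Paley–Zygmund inequality, $\sum_jN_j=\infty$ on a set of positive measure.

The sets $S_j$ shrink to $e_1$ without containing it. So for $\Gamma g$ in this set, the point $x=ge_1$ has the following property: for every $C$, there are infinitely many $\gamma$ with $|\gamma x-e_1|\le\psi(C\|\gamma\|)$. This property is $\Gamma$-invariant, and $\Gamma$ acts ergodically on $\mathbb R^2$ by Moore's theorem. It therefore holds almost everywhere. ∎

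## 5. Covering at the optimal scale in the plane

**Proposition 5.** For each $\varepsilon\in(0,1)$ there is $c>0$ with the following property. Suppose that $L\ge2$, $0<\delta\le1/4$, $\delta L\ge L^\varepsilon$, and
$$L\,|v|\,(|v_1|+\delta|v_2|)\ge L^\varepsilon\quad\text{for all }v=(v_1,v_2)\in\Lambda_g.\tag{5.1}$$
Then the complement in $X$ of
$$\{\Gamma g\,h(r,t,s):|r|\le1,\ |t-1|\le\delta,\ |s|\le L\}$$
has measure $O(L^{-c})$.

*Proof.* We may assume that $L$ is large. Fix a smooth probability density $\phi$ supported in $[-1,1]$, and let $\phi_\eta(u)=\eta^{-1}\phi(u/\eta)$. Define probability densities on $G$ and on $X$ by
$$f_\eta(h(r,t,s))=\frac{\phi(r)\,\phi_\eta(t-1)\,\phi_L(s)}{\kappa t},\qquad N_\eta(\Gamma h)=\sum_\gamma f_\eta(g^{-1}\gamma h).$$
It suffices to prove $\|N_\delta-1\|_1\ll L^{-c}$.

**Step 1: fine scales.** We claim that for $\delta\le\eta\le1/8$,
$$\|N_\eta-N_{2\eta}\|_2^2\ll\eta+L^{-\varepsilon}\log L.\tag{5.2}$$
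Put $f=f_\eta-f_{2\eta}$. The left side equals
$$\sum_{\xi\in g^{-1}\Gamma g}I(\xi),\qquad I(\xi)=\int f(h)f(\xi h)\,dm(h).$$
Write $\xi=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. By (3.3), $I(\xi)=0$ unless $|b|\le4L$ and $\|\xi\|\ll1+|b|$.

*Non-special terms with $|b|\le1$.* By Lemma 4 there are $O(1)$ of these. Each is at most $\|f\|_2^2\ll1/(\eta L)\le L^{-\varepsilon}$.

*Non-special terms with $|b|>1$.* Put $\Delta(t)=\phi_\eta(t-1)-\phi_{2\eta}(t-1)$ and $\Phi(u)=\int\phi(s)\phi(s+u)\,ds$. Integrate in $s$, and change variables from $r$ to $t'=t(a+br)$. This gives
$$I(\xi)=\frac1{\kappa|b|L}\iint\Delta(t)\Delta(t')K(t,t')\,dt\,dt',$$
where
$$K(t,t')=\frac1{tt'}\,\phi\Big(\frac{t'/t-a}b\Big)\,\phi\Big(\frac{d-t/t'}b\Big)\,\Phi\Big(\frac b{Ltt'}\Big).$$
Since $1<|b|\le4L$, the function $K$ has Lipschitz constant $O(1)$ on $[3/4,5/4]^2$. The function $\Delta$ has integral zero, has $L^1$ norm at most $2$, and is supported in $|t-1|\le2\eta$. Hence $|I(\xi)|\ll\eta/(|b|L)$. By Lemma 4 and dyadic summation, these terms total $O(\eta)$.

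*Special terms.* Let $v$ be the chosen shortest vector of $\Lambda_g$. Fix $h(r,t,s)\in\operatorname{supp}f$, with first column $z$. By (3.2), along a special coset the point $\xi z$ moves in steps $\pm t(v_1r-v_2)v$, and $b$ moves in steps $\pm v_1^2$. So the number of special $\xi$ with $\xi h\in\operatorname{supp}f$ is
$$\ll1+\min\Big\{\frac L{v_1^2},\ \frac{\eta}{|v_1r-v_2|\,(|v_1|+\eta|v_2|)}\Big\}.$$

If $|v_2|\ge2|v_1|$, then $|v_1r-v_2|\asymp|v|$ for $|r|\le1$. Otherwise $|v_1|\asymp|v|$, and the integral of the minimum over $|r|\le1$ is $O(\eta|v|^{-2}\log L)$. In both cases, (5.1) bounds this integral by $O(\eta L^{1-\varepsilon}\log L)$.

Since $|f|\ll1/(\eta L)$, the special terms total
$$\ll(\eta L)^{-1}(1+\eta L^{1-\varepsilon}\log L)\ll L^{-\varepsilon}\log L.$$
This proves (5.2).

**Step 2: a coarse scale.** Let $U_s=h(0,1,s)$. We use polynomial mixing of the horocycle flow (see [K, §2.5]). It provides $\beta\in(0,1)$ such that every probability density $\Psi\in C_c^\infty(X)$ satisfies
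$$|\langle\Psi(\cdot\,U_s),\Psi\rangle-1|\ll(1+|s|)^{-\beta}\|\Psi\|_{C^1}^2.\tag{5.3}$$

Put $S=L^{\varepsilon/2}$, $\ell=S/L$ and $\sigma=L^{-\varepsilon\beta/32}$. Let $\rho$ be the least number $2^j\delta$, with $j\ge0$, that is at least $\sigma$. Summing (5.2) over dyadic scales gives
$$\|N_\delta-N_\rho\|_2\ll\sigma^{1/2}+L^{-\varepsilon/2}(\log L)^2.$$
It remains to estimate $\|N_\rho-1\|_1$.

Put $g_r=g\,h(r,1,0)A_\ell$. We first show, by the standard non-divergence argument, that
$$|\{r\in[-1,1]:\lambda(g_r)<\sigma\}|\le12\sigma.\tag{5.4}$$
The vectors of $\Lambda_{g_r}$ are $v(r)=(\ell^{1/2}v_1,\ \ell^{-1/2}(v_2-rv_1))$ with $v\in\Lambda_g$. The intervals $J_v=\{r\in[-1,1]:|v(r)|<1\}$ are disjoint for distinct pairs $\pm v$. By (5.1) we have $|v|^2/\ell\ge S/2\ge1$, so $J_v\ne[-1,1]$.

Suppose that $|v(r)|<\sigma\le1/2$ for some $r\in[-1,1]$. Then on $\overline{J_v}$ the absolute value of the second coordinate passes from below $1/2$ to at least $\sqrt3/2$. This coordinate is linear in $r$, so $\{r\in J_v:|v(r)|<\sigma\}$ has length at most $6\sigma|J_v|$. Summing over $\pm v$ proves (5.4).

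Now $N_\rho$ is the density of the random point $\Gamma g\,h(r,t,s)$, where $r$, $t-1$, $s$ are independent with densities $\phi,\phi_\rho,\phi_L$. Replace $r$ by $r+\ell r_1$ and $s$ by $s+s_1/\ell$, where $r_1,s_1$ are further independent variables with density $\phi$. This changes the law by $O(\ell+1/S)$ in total variation. By (3.4), the new point is
$$\Gamma g_r\,h(r_1,t,s_1)\,U_{\ell s}\,A_\ell^{-1}.$$

Fix $r$ with $\lambda(g_r)\ge\sigma$. The density of $h(r_1,t,s_1)$ on $G$ is supported in a fixed compact set and has $C^1$ norm $O(\rho^{-2})$. By Lemma 4, the density $\Psi$ of $\Gamma g_rh(r_1,t,s_1)$ therefore satisfies $\|\Psi\|_{C^1}\ll\rho^{-2}\sigma^{-2}\le\sigma^{-4}$.

The variable $\ell s$ has density $\phi_S$. So by (5.3), the conditional density of the new point is within $O(S^{-\beta/2}\sigma^{-4})$ of $1$ in $L^2$. Together with (5.4), this gives
$$\|N_\rho-1\|_1\ll\ell+S^{-1}+\sigma+L^{-\varepsilon\beta/8}.\qquad∎$$

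In the next two proofs we take $0<\nu<1/2$, $\delta=T^{-\nu}$ and $L=\delta T$. Then $\delta L=T^{1-2\nu}$.

### Proof of Theorem 2(b)

Conjugate so that $y=e_1$, and take $g=A_\delta$. The vectors of $\Lambda_g$ are $(\delta^{1/2}w_1,\delta^{-1/2}w_2)$ with $w\in\Lambda$. The left side of (5.1) is therefore at least $\delta L|w|^2\gg T^{1-2\nu}$, and Proposition 5 applies.

Translate its conclusion by $A_\delta^{-1}$ and use (3.4). The image of $F(3\delta,CT)$ then covers $X$ outside a set of measure $O(T^{-c})$, for some $c>0$. Borel–Cantelli along $T=2^j$ and (2.1) give $\hat\mu(x,y)\ge\nu$ for almost every $x$. ∎

### Proof of Theorem 3

Conjugate so that $x=e_1$. Since $\Gamma x$ is dense and $\Lambda$ is discrete, $w_2\ne0$ for all $w\in\Lambda$.

Take $g=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)A_T$. Then $g\,h(r,t,s)\,g^{-1}=h(s/T,t,Tr)^{-1}$, and the vectors of $\Lambda_g$ are
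$$v=(T^{1/2}w_2,\ -T^{-1/2}w_1),\qquad w\in\Lambda.$$
Whenever (5.1) holds, Proposition 5 shows that the image of $F(3\delta,CT)^{-1}$ covers $X$ outside a set of measure $O(T^{-c})$. So along any lacunary sequence of such $T$, almost every $y$ eventually admits a $\gamma$ with
$$\|\gamma\|\ll T,\qquad|\gamma x-y|\ll T^{-\nu}.$$

*The exponent $\mu$.* For each pair $\pm w$, the set $\{T>0:|v|<1\}$ is a bounded open interval. These intervals are disjoint, so they cannot cover a half-line. Hence $\lambda(g)\ge1$ for arbitrarily large $T$. For such $T$, the left side of (5.1) is at least $\delta L$. Thus $\mu(x,y)\ge1/2$ for almost every $y$.

*The lower bound for $\hat\mu$.* We may assume $\omega(x)<\infty$. Let $\omega>\max\{2,\omega(x)\}$ and $\nu<1/\omega$. If $|w_2|\ge|w_1|$, then $|v_1|\gg T^{1/2}$ and (5.1) is clear. Otherwise put $q=|w|$. Then
$$L|v|(|v_1|+\delta|v_2|)\ge\delta T(|v_1v_2|+\delta v_2^2)\gg\delta Tq^{1-\omega}+\delta^2q^2\ge T^{1/\omega-\nu}.$$
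For the last inequality, use the first term if $q\le T^{1/\omega}$ and the second term otherwise. So (5.1) holds for all large $T$ with a fixed $\varepsilon$, and $\hat\mu(x,y)\ge\nu$ for almost every $y$.

*The upper bound for $\hat\mu$.* For $\mathrm{SL}_2(\mathbb Z)$ this bound is in [LN1]. In general, let $1<\omega<\omega(x)$. There are $w\in\Lambda$ with $q=|w|$ arbitrarily large and $|w_2|\le q^{-\omega}$.

Put $T=q^\omega$ and fix $K>1$. Suppose that $\|\gamma\|\le T$ and $|\gamma x|\le K$. Then $w'=\gamma w\in\Lambda$ satisfies
$$w'=w_1\gamma x+O(1),\qquad\gamma x\wedge w'=w_2.$$
There are $O_K(q^2)$ possible $w'$, and each confines $\gamma x$ to a segment of length $O(1/q)$. For $\nu'>1/\omega$, the $T^{-\nu'}$-neighbourhood of these segments has area $O_K(q^{1-\nu'\omega})$, which tends to $0$. Hence $\hat\mu(x,y)\le1/\omega$ for almost every $y$. Together with §2, this completes the proof. ∎

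## 6. Counting endomorphisms of a random lattice

This section and the next are independent of §§3–5.

Let $\mathcal L_n$ be the probability space of unimodular lattices in $\mathbb R^n$. It equals $G^\pm/\mathrm{GL}_n(\mathbb Z)$, where $G^\pm$ is the group of matrices of determinant $\pm1$. Let $\mathcal L_n(M)$ consist of the lattices with no nonzero vector shorter than $1/M$. By Minkowski's theorems, each of these has a basis of vectors of length $O(M^{n-1})$.

Let $B$ be the unit ball, and let $\mathcal E$ be a centred ellipsoid with semi-axes $\rho_1\ge\dots\ge\rho_n$. For a subspace $V$ put
$$D(V)=\operatorname{vol}(\mathcal E\cap V)/\operatorname{vol}(B\cap V).$$
For a full flag $(W_j)$ put $D_j=D(W_j)$, with $D_0=1$. The symbol $\mathbb E$ denotes the rotation-invariant average over flags.

Call a rational conjugacy class $\mathcal O$ of integer matrices *admissible* if every nonzero complex eigenvalue has a one-dimensional eigenspace. For $Z\in\mathcal O$, let $n=r_0>r_1>\dots>r_l=r$ be the distinct ranks of the powers of $Z$. Thus $r$ is the number of nonzero eigenvalues, counted with multiplicity. Put
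$$w_{\mathcal O}=D_1\cdots D_{r-1}\prod_{j=1}^lD_{r_j}^{\,r_{j-1}-r_j}.$$
Let $N_{\mathcal O}(L)$ count the linear maps $Z$ with $ZL\subset L$ and $ZB\subset\mathcal E$ whose matrix in a basis of $L$ lies in $\mathcal O$.

**Proposition 6.** Let $M\ge2$ and suppose that all $\rho_i$ lie in $[1/M,M]$. Then, uniformly over admissible $\mathcal O$,
$$\int_{\mathcal L_n(M)}N_{\mathcal O}(L)\,dL\ll M^\varepsilon\,\mathbb E\,w_{\mathcal O}.$$

We need two lemmas.

**Lemma 7.** Let $\chi\in\mathbb Z[t]$ be monic of degree $n$, and let $\alpha(\iota)$ be the number of ideals of index $\iota$ in $\mathbb Z[t]/(\chi)$. Then $\sum_\iota\alpha(\iota)\iota^{-1-\varepsilon}\ll1$, uniformly in $\chi$.

*Proof.* Lustig's formula ([Lu]; see also [Ly, Example 4.3]) concerns a two-dimensional regular local ring with residue field $\mathbb F_q$. It states that the Dirichlet series counting its ideals of finite index is $\prod_{j\ge1}(1-q^{j-1-js})^{-1}$.

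This applies to the localization of $\mathbb Z[t]$ at any maximal ideal. Over each prime $p$, at most $n$ maximal ideals contain $\chi$. By primary decomposition, our sum is at most
$$\prod_p\prod_{j\ge1}(1-p^{-1-j\varepsilon})^{-n}=\prod_{j\ge1}\zeta(1+j\varepsilon)^n<\infty.\qquad∎$$

**Lemma 8.** Let $j\le n$ and let $\mathcal K\subset(\mathbb R^n)^j$ be a symmetric convex body. The mean over $L\in\mathcal L_n$ of the number of linearly independent tuples in $L^j\cap\mathcal K$ is $O(\operatorname{vol}\mathcal K)$.

*Proof.* For $j<n$ the mean equals $\operatorname{vol}\mathcal K$, by the Siegel–Rogers formula [R].

Let $j=n$. By Hermite normal form, the integer matrices with $0<|\det|\le N$ form $O(N^n)$ left $\mathrm{GL}_n(\mathbb Z)$-orbits. Up to a constant, an orbit with $|\det|=\iota$ contributes the volume of $\{g\in G^\pm:\iota^{1/n}g\in\mathcal K\}$.

Put $t(g)=\max\{t:tg\in\mathcal K\}$. The total is then $\ll\int t(g)^{n^2}dg$. By polar coordinates, this integral is a constant times $\operatorname{vol}\mathcal K$. ∎

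*Proof of Proposition 6.* We use induction on $n$. The cases $n=1$ and $\mathcal O=\{0\}$ are trivial.

**Case 1: $Z$ is invertible.** Admissibility then implies that $Z$ has cyclic vectors. Let $\chi$ be its characteristic polynomial.

Take $R=CM^n$ with $C$ a large constant. For $L\in\mathcal L_n(M)$, consider the grid $\{0,\dots,n\}^n$ in a short basis of $L$. The set $L\cap R\mathcal E$ contains $\gg R^nD_n$ disjoint translates of this grid.

The polynomial $\det(v,Zv,\dots,Z^{n-1}v)$ is nonzero of degree $n$, so it cannot vanish on a whole translate. Thus each $Z$ has $\gg R^nD_n$ cyclic vectors in $L\cap R\mathcal E$. We count pairs $(Z,v)$ and divide by $R^nD_n$.

The group $\mathrm{GL}_n(\mathbb Z)$ acts freely on the integral pairs $(Z,v)$ with $v$ cyclic and characteristic polynomial $\chi$. Let $\iota=|\det(v,Zv,\dots,Z^{n-1}v)|$ and $\mathcal R=\mathbb Z[t]/(\chi)$. Identifying $v$ with $1$, an orbit corresponds to an $\mathcal R$-submodule of $\mathcal R\otimes\mathbb Q$ that contains $\mathcal R$ with index $\iota$. Since $\operatorname{Hom}(\mathcal R,\mathbb Z)\cong\mathcal R$ as $\mathcal R$-modules, duality shows that there are $\alpha(\iota)$ such orbits.

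Each such pair is $G^\pm$-equivalent to $(C_\chi,\iota^{1/n}e_1)$, where $C_\chi$ is the companion matrix with ones on the subdiagonal. By unfolding, each orbit contributes a constant times
$$I_\iota=\operatorname{vol}\{g\in G^\pm:\ gC_\chi g^{-1}B\subset\mathcal E,\ \ \iota^{1/n}ge_1\in R\mathcal E\}.$$

Write $g=oua$, with $o$ orthogonal, $u$ upper unipotent, and $a=\operatorname{diag}(a_i)$ positive of determinant one. Haar measure is $do\,du\,da$. Use the flag $W_j=o\langle e_1,\dots,e_j\rangle$.

The matrix $Y=uaC_\chi a^{-1}u^{-1}$ vanishes below the subdiagonal, and its subdiagonal entries are $d_i=a_{i+1}/a_i$. The conditions defining $I_\iota$ imply
$$d_i\le M,\qquad(a_1/D_1)^n\le R^n/\iota.\tag{6.1}$$
Since $\prod a_i=1$, it follows that $|\log a_i|\ll\log M$ and $\iota\le M^{O(1)}$.

Fix $o$ and $a$. Comparing entries in $Yu=u(aC_\chi a^{-1})$ gives, for $i<j$,
$$Y_{i+1,j}=-d_iu_{ij}+(\text{a function of the lower rows of }u\text{ and of the }u_{ij'}\text{ with }j'<j).$$
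So $u\mapsto(Y_{ij})_{2\le i\le j\le n}$ is a triangular change of variables. Its Jacobian has absolute value $\prod d_i^{\,n-i}=a_1^{-n}$.

Column $j$ of $Y$ lies in $o^{-1}\mathcal E$, and its entries below position $j$ are prescribed. Hence $(Y_{2j},\dots,Y_{jj})$ lies in the projection along $e_1$ of a slice of $o^{-1}\mathcal E$ parallel to $\mathbb R^j$. This projection has volume $O(D_j/D_1)$. By (6.1), the permitted $u$ have measure
$$\ll a_1^n\prod_{j=2}^n\frac{D_j}{D_1}\le\frac{R^nD_n}\iota\,D_1\cdots D_{n-1}.$$

Therefore $I_\iota\ll(\log M)^{n-1}R^nD_n\,\iota^{-1}\,\mathbb E\,w_{\mathcal O}$. Multiply by $\alpha(\iota)$, sum over $\iota\le M^{O(1)}$, and apply Lemma 7. This completes Case 1.

**Case 2: $Z$ has rank $p=r_1$ with $0<p<n$.** Let $V=\operatorname{im}Z$ and $L_1=L\cap V$, and let $H$ be the covolume of $L_1$.

Since $L\in\mathcal L_n(M)$ and $ZL\subset L_1$, we have $|\log H|\ll\log M$. The unimodular rescaling of $L_1$ lies in $\mathcal L_p(M^{O(1)})$. The map $Z_1=Z|_V$ preserves $L_1$ and sends $B\cap V$ into $\mathcal E\cap V$. It belongs to an admissible class $\mathcal O_1$ determined by $\mathcal O$, and
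$$w_{\mathcal O}=D_p^{\,n-p}\,w_{\mathcal O_1}.$$

Let $L_2$ be the projection of $L$ to $V^\perp$, which has covolume $1/H$. Then
$$L=\{z+v:z\in L_2,\ v\in\theta(z)\}\quad\text{for some }\theta\in\operatorname{Hom}(L_2,V/L_1).$$
We use the standard unfolding along the stabilizer of a $p$-plane. It turns the mean over $L$ of a sum over primitive rank $p$ sublattices into an integral against
$$\text{const}\cdot dV\;H^{n-1}dH\;dL_1\,dL_2\,d\theta.\tag{6.2}$$
Here $V$, the rescaled lattices $L_1,L_2$, and $\theta$ carry their invariant probability measures.

Fix $V,L_1,Z_1$. An extension $Z$ is determined by $Y=Z|_{V^\perp}\in\operatorname{Hom}(V^\perp,V)$. This map lies in the symmetric convex body
$$\mathcal K=\{Y:Y(B\cap V^\perp)\subset\mathcal E\cap V\},\qquad\operatorname{vol}\mathcal K\asymp D(V)^{n-p}.$$
The condition $ZL\subset L$ says that $Y\equiv-Z_1\theta$ modulo the lattice $\operatorname{Hom}(L_2,L_1)$, which has covolume $H^n$.

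Let $U=\operatorname{im}Z_1$. As $\theta$ varies, $Z_1\theta$ is uniformly distributed on the torus $\operatorname{Hom}(L_2,U/(U\cap L_1))$. The reduction $\bar Y=Y\bmod U$ maps $L_2$ into $L_1/(U\cap L_1)$. It has full rank $\dim(V/U)$, because $Z$ maps onto $V$.

For a given $\bar Y$, the mean over $\theta$ of the number of its lifts in $\mathcal K$ is the volume of a fibre of $\mathcal K$, divided by the covolume of $\operatorname{Hom}(L_2,U\cap L_1)$. By Brunn's theorem, the central fibre has the largest volume.

Next apply Lemma 8 to the dual of $L_2$. The mean number of possible $\bar Y$ is $\ll$ the volume of the projection of $\mathcal K$, divided by the covolume of $\operatorname{Hom}(L_2,L_1/(U\cap L_1))$.

For a symmetric convex body, the volume of a central section times the volume of the complementary projection is $\ll$ the volume of the body [RS]. The two covolumes multiply to $H^n$. So the mean number of extensions is
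$$\ll D(V)^{n-p}H^{-n}.$$

Insert this into (6.2). The integral of $dH/H$ is $O(\log M)$, and the inductive hypothesis bounds the mean number of $Z_1$. A random flag in a random $p$-plane is the initial part of a random full flag. The total is therefore $\ll M^\varepsilon\,\mathbb E\,w_{\mathcal O}$. ∎

**Corollary 9.** If in addition $\rho_2\le1$, then
$$\int_{\mathcal L_n(M)}N_{\mathcal O}(L)\,dL\ll M^\varepsilon\prod_{j=1}^r(\rho_{j+1}\cdots\rho_n).$$

*Proof.* Let $\pi_s$ be the product of the $s$ smallest semi-axes. It is non-increasing for $0\le s\le n-1$. Interlacing of singular values gives $D_i/D_j\ge\pi_{i-j}$ for $i\ge j$. So for $r_j\le i<r_{j-1}$ we have $D_{r_j}\le D_i/\pi_{i-r}$. Consequently
$$w_{\mathcal O}\le\frac{D_1\cdots D_{n-1}}{\pi_0\pi_1\cdots\pi_{n-r-1}}.$$

The ratios $D_i/D_{i-1}$ are the diagonal Iwasawa coordinates of $\mathcal E$ relative to the flag. By the definition of Harish-Chandra's function $\Xi$,
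$$\mathbb E[D_1\cdots D_{n-1}]=(\rho_1\cdots\rho_n)^{(n-1)/2}\,\Xi(\operatorname{diag}\rho_i).$$
His estimate [Kn, Proposition 7.15] states that
$$\Xi(\operatorname{diag}\rho_i)\ll(\log M)^{O(1)}\prod_i\rho_i^{\,i-(n+1)/2}.$$
Hence $\mathbb E[D_1\cdots D_{n-1}]\ll M^\varepsilon\prod\rho_i^{\,i-1}=M^\varepsilon\pi_0\cdots\pi_{n-1}$. After division, the remaining factor is $\pi_{n-r}\cdots\pi_{n-1}$, as claimed. ∎

## 7. Proof of Theorem 1

The case $n=2$ follows from Theorem 2(b), so let $n\ge3$. By §2, we need only prove $\hat\mu\ge\mu^*$ almost everywhere.

We may pass to a subgroup of finite index. So we assume that all $\gamma\in\Gamma$ satisfy $\gamma\equiv I\pmod q$, where $q=q(n)$ is chosen below. For large $T$ put
$$\delta=T^{-\mu^*},\qquad Q=T^{n-k},\qquad\text{so that }Q\delta^k=Q^{1/n}.$$

**Step 1: a box.** Fix a small $c=c(n)>0$. Let $F_0$ be the set of $h\in G$ such that
$$|h_{ij}-1_{i=j}|\le c\delta\quad(j\le k),\qquad|h_{ij}-T\,1_{i=j}|\le cT\quad(j>k,\ (i,j)\ne(n,n)).$$
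The cofactor $\Delta$ of $h_{nn}$ satisfies $\Delta\asymp T^{n-k-1}$. The equation $\det h=1$ then determines $h_{nn}$, and gives $h_{nn}=O(T)$. Haar measure is a constant times $\Delta^{-1}\prod_{(i,j)\ne(n,n)}dh_{ij}$. Hence
$$F_0\subset F(\delta,CT),\qquad m(F_0)\asymp\delta^{nk}T^{(n-1)(n-k)}=1.$$

Let $N(g,g')=\#\{\gamma:g'^{-1}\gamma g\in F_0\}$, and let $\Omega\subset X\times X$ be the set where $N>0$. Writing $1_\Omega=N/N$ and unfolding in $g'$ gives
$$(m\times m)(\Omega)=\int_{F_0}\int_X\frac{dg\,dh}{N(g,gh^{-1})}.\tag{7.1}$$

**Step 2: there are few close returns.** Fix $h\in F_0$, and put $d=\operatorname{diag}(\delta^{-1}I_k,T^{-1}I_{n-k})$. Suppose that $h'=hg^{-1}\gamma g$ lies in $F_0$. Then $\|(h'-h)d\|\le C$. So the map
$$Z=q^{-1}(gd)^{-1}(\gamma-I)(gd)=q^{-1}(hd)^{-1}(h'-h)d$$
sends $B$ into the ellipsoid $\mathcal E=(C/q)(hd)^{-1}B$. It also preserves the lattice $(gd)^{-1}\mathbb Z^n$. As $\Gamma g$ varies over $X$, the unimodular rescaling of this lattice is uniformly distributed in $\mathcal L_n$.

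We next find the semi-axes of $\mathcal E$. We have $hd=\delta^{-1}\operatorname{diag}(I_k,0)+O(1)$. Hence the $k$ smallest singular values of $(hd)^{-1}$ are $\asymp\delta$, and the others are $\gg1$. The product of all of them is $Q\delta^k$. The largest is at least $((hd)^{-1})_{nn}=T\Delta\asymp Q$. They are therefore comparable to
$$(Q,1,\dots,1,\underbrace{\delta,\dots,\delta}_{k}),$$
with constants depending only on $n$. Choose $q$ so large that $\mathcal E$ has $\rho_2<1$.

Every such $Z$ is now admissible. Indeed, suppose an eigenvalue has an eigenspace of dimension at least two. Its modulus is then at most the second singular value of $Z$, so it is less than $1$. The same holds for all its Galois conjugates. Being an algebraic integer, it must be zero.

Suppose that $Z$ has $r\ge1$ nonzero eigenvalues. Its characteristic polynomial is determined by the integers
$$c_j=\operatorname{tr}\textstyle\bigwedge^jZ\ll\rho_1\cdots\rho_j,\qquad1\le j\le r.$$
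The equation $\det(I+qZ)=1$ determines $c_1$ from the others. All the products $\rho_1\cdots\rho_j$ are $\gg1$. So there are $\ll\prod_{j=2}^r(\rho_1\cdots\rho_j)$ possible polynomials, and each belongs to $O(1)$ rational conjugacy classes.

Apply Corollary 9, with $M$ a fixed large power of $T$. The integral over $\mathcal L_n(M)$ of the number of these $Z$ is
$$\ll T^\varepsilon\prod_{j=2}^r(\rho_1\cdots\rho_j)\prod_{j=1}^r(\rho_{j+1}\cdots\rho_n)=T^\varepsilon\,\frac{(\rho_1\cdots\rho_n)^r}{\rho_1}\asymp T^\varepsilon Q^{r/n-1}\le T^\varepsilon.$$
For $r=0$, the corollary gives $O(T^\varepsilon)$ directly.

The measure of $\mathcal L_n(M)$ tends to $1$. By Markov's inequality, $N(g,gh^{-1})\ll T^\varepsilon$ on a subset of $X$ of measure at least $1/2$. This is uniform in $h$, so (7.1) yields
$$(m\times m)(\Omega)\gg T^{-\varepsilon}.\tag{7.2}$$

**Step 3: from (7.2) to almost every pair.** Embed $\mathrm{SL}_2(\mathbb R)$ in the first two coordinates if $k\ge2$, and in the last two if $k=1$. In both cases it preserves the column space of $E$.

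We use the following standard bound [HT, Chapter V, §3]. Let $n\ge3$, and let $\pi$ be a unitary representation of $G$ with no nonzero invariant vector. Then for $\mathrm{SO}(2)$-fixed unit vectors $f_1,f_2$ and $S\ge1$,
$$|\langle\pi(\operatorname{diag}(S,S^{-1}))f_1,f_2\rangle|\ll S^{-1/2}.$$
By the Howe–Moore theorem, this applies to the diagonal action of $G$ on the mean-zero functions in $L^2(X\times X)$. So averaging over
$$\sigma\in\mathrm{SO}(2)\operatorname{diag}(S,S^{-1})\mathrm{SO}(2)$$
is an operator of norm $O(S^{-1/2})$ on that space.

Take $S=T^{2\varepsilon}$ and apply this operator to $1_\Omega$. By Chebyshev's inequality and (7.2), the average vanishes only on a set of measure
$$\ll S^{-1}/(m\times m)(\Omega)\ll T^{-\varepsilon}.$$
Outside that set, $(\Gamma g\sigma,\Gamma g'\sigma)\in\Omega$ for some $\sigma$. Hence some $\gamma\in\Gamma$ satisfies
$$g'^{-1}\gamma g\in\sigma F_0\sigma^{-1}\subset F(T^{4\varepsilon}\delta,\ CT^{1+4\varepsilon}).$$

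Borel–Cantelli along $T=2^j$ and (2.1) now give $\hat\mu\ge(\mu^*-4\varepsilon)/(1+4\varepsilon)$ almost everywhere. Letting $\varepsilon\to0$ completes the proof. ∎
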